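\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\La}{\Lambda}

\begin{document}

\title{On the pluriclosed flow on compact complex surfaces of class VII}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a Kato surface and $\om_0$ any pluriclosed metric on $S$. We show that the pluriclosed flow starting at $\om_0$ exists for all time. The principal case is that of intermediate and Inoue--Hirzebruch surfaces, where we use the twisted logarithmic $1$-form of $S$. Minimal non-K\"ahler surfaces with $c_1^2=0$ are treated along the way. With the recently announced proof of the GSS conjecture and Streets' theorem on K\"ahler manifolds, this establishes the maximal existence conjecture of Streets and Tian for all minimal compact complex surfaces.
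\end{abstract}

\maketitle

\section{Introduction}

A minimal compact complex surface $S$ belongs to class VII$_0^+$ if $b_1(S)=1$ and $b_2(S)\ge1$. It is a Kato surface if it also contains a global spherical shell (GSS). Kato surfaces are of three types: Enoki, intermediate and Inoue--Hirzebruch. In \cite{D24}, G.~Dloussky characterizes the last two types by the existence of a twisted logarithmic $1$-form $\theta\in H^0(S,\Omega^1(\log D)\otimes\mathcal L_\lambda)$ with $\lambda>1$. His aim was the GSS conjecture, according to which every surface in VII$_0^+$ is a Kato surface. A proof of this conjecture has since been given in the preprints \cite{OA,Li}.

The metric side of the classification is the geometrization program of J.~Streets and G.~Tian \cite{ST10,ST13,S20}. Every compact complex surface carries pluriclosed metrics, i.e.\ Hermitian metrics with $\p\bar\p\om=0$. The pluriclosed flow
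$$\p_t\om=-\rho_B^{1,1}(\om),$$
where $\rho_B$ is the Ricci form of the Bismut connection, extends the K\"ahler--Ricci flow to these metrics. The program rests on the following conjecture, for which class VII$_0^+$ was a main motivation.

\begin{conj}[{\cite[Conjecture 5.2]{ST13}}]\label{ST}
The pluriclosed flow starting at $\om_0$ exists as long as the Aeppli class of $\om_0-t\rho_B^{1,1}(\om_0)$ contains a pluriclosed metric.
\end{conj}

On a minimal non-K\"ahler surface it predicts existence for all time. For arbitrary initial metrics the conjecture has been proved, among other cases, on
\begin{itemize}
\item minimal non-K\"ahler surfaces of Kodaira dimension $\ge0$ and Bismut-flat manifolds, such as the standard Hopf surface \cite{GJS},
\item Oeljeklaus--Toma manifolds \cite{SW} and certain fibrations \cite{FSV},
\item compact K\"ahler manifolds \cite{S26}.
\end{itemize}
To our knowledge it was not known on any intermediate or Inoue--Hirzebruch surface. (For the Chern--Ricci flow on Kato surfaces, which reduces to a scalar equation, see \cite{AC}.) We prove the following (Theorem \ref{main} and Corollary \ref{all}).
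\begin{enumerate}
\item \emph{On every Kato surface, the pluriclosed flow exists on $[0,\infty[$ for every pluriclosed initial metric.} The same holds on minimal non-K\"ahler surfaces with $c_1^2=0$.
\item Consequently, by \cite{OA,Li} and \cite{S26}, \emph{Conjecture \ref{ST} holds for all minimal compact complex surfaces.}
\end{enumerate}
The proof of (1) does not use these three preprints.

The proof goes as follows. Suppose that the flow lives on a finite interval $[0,T[$. We split $\log(\om_t^2/\om_0^2)$ into a part $\phi$ produced by the torsion and a part $\psi$ produced by the canonical bundle, and we denote by $\La$ the size of $-\psi$. In Section 2 we show that the flow extends if $\La$ is bounded. In Section 3 we show that $-\psi$ is dominated by the Newtonian potential of one fixed positive $dd^c$-closed current. Away from the curves and from a small set where its Lelong numbers are large, the set where $-\psi$ is of order $\La$ therefore has measure smaller than any exponential $e^{-C\La}$. In Section 4 we use the twisted form $\theta$ to bound the ellipticity of the flow by $e^{C\La}$ away from the curves. This forces the same set to have measure at least $e^{-C\La}$, and in Section 5 we conclude that $\La$ is bounded.

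Several tools are borrowed. Proposition \ref{mono} is a complex form of Streets' monotonicity of the generalized scalar curvature \cite{S23}. Torsion potentials come from \cite{S16}, the entropy computation follows \cite{Pe}, and Lemma \ref{glue} is Richberg's patching argument. The comparison with an auxiliary Monge--Amp\`ere equation is in the manner of \cite{GPT}.

\section{An extension criterion}

\subsection{Notations and known results}
Until Theorem \ref{main}, $S$ is a minimal compact complex surface with $b_1$ odd, and $\om=\om_t=ig_{j\bar k}dz_j\wedge d\bar z_k$, $0\le t<T<\infty$, solves the pluriclosed flow. Constants $C$ may depend on this solution and on $T$, but not on $t$. Dependence on other parameters is displayed. Norms and traces refer to $\om_t$ unless a subscript gives another time. Distances and balls refer to $\om_0$, and $|A|$ is the $\om_0$-volume of $A\subset S$ divided by that of $S$.

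We put $dd^c=i\p\bar\p$, $dV=\om^2/2$, $\Delta=\tr dd^c$ and $\Box=\p_t-\Delta$. A function is \emph{caloric} if $\Box u=0$ and a \emph{subsolution} if $\Box u\le0$. For a $(1,0)$-form $\xi$ let $\dv\xi=g^{k\bar l}\p_{\bar l}\xi_k$ and $(\p\xi)_{jk}=\p_j\xi_k-\p_k\xi_j$. Define $\eta$ by $\p\om=\eta\wedge\om$, so that the torsion is
$$H_{jk\bar l}=\p_jg_{k\bar l}-\p_kg_{j\bar l}=\eta_jg_{k\bar l}-\eta_kg_{j\bar l},\qquad \eta_j=g^{k\bar l}H_{jk\bar l}.$$
The pluriclosed condition reads $\dv\eta=-|\eta|^2$. For real functions $p,u$,
\begin{equation}\label{parts}
\int p\,\dv\xi\,dV=-\int\langle\xi,\p p+p\eta\rangle\,dV,\qquad \int\Delta u\,dV=0.
\end{equation}
If $\mathsf S$ is the second Ricci curvature of the Chern connection, the flow is \cite{ST10}
\begin{equation}\label{flow}
\dot g_{j\bar k}=\p_j\p_{\bar k}\log\det g-\p_{\bar k}\eta_j-\p_j\overline{\eta_k}=-\mathsf S_{j\bar k}+|\eta|^2g_{j\bar k}.
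\end{equation}
In particular $\Box\log\det g=2|\eta|^2$ and $\dot H_{jk\bar l}=-\p_{\bar l}(\p\eta)_{jk}$.

For a real $(1,1)$-form $\alpha$ on $S$, let $w_\alpha$ be the solution of
$$\Box w_\alpha=\tr\alpha,\qquad w_\alpha(\cdot,0)=0.$$
It is linear and monotone in $\alpha$. It is bounded if $\alpha=dd^cu$, since $w_\alpha+u$ is then caloric. Let $\chi=dd^c\log\det g_0$ be the curvature form of $K_S$, and put
$$w=w_{\om_0},\qquad \psi=w_\chi,\qquad \phi=\log(\om^2/\om_0^2)-\psi,\qquad V=\eta-\tfrac12\p\phi,$$
$$\La=\La(t)=2+\max_{S\times[0,t]}(-\psi),\qquad \Phi=\Phi(t)=\max_{S\times[0,t]}\phi.$$
Then $\Box\phi=2|\eta|^2$, $\phi\ge0$, and
\begin{equation}\label{flowV}
\dot g_{j\bar k}=\chi_{j\bar k}+\p_j\p_{\bar k}\psi-\p_{\bar k}V_j-\p_j\overline{V_k}.
\end{equation}
Thus $\om_t-\om_0-t\chi$ is the $(1,1)$-part of an exact form. We shall use three known facts.

\smallskip
(a) There is a holomorphic vector bundle containing $\Omega^1_S$, with Hermitian metrics $G_t$ which induce $g_t$ on $\Omega^1_S$, such that $-\dot G$ is the $g_t$-trace of the curvature of $G$. The flow extends beyond $T$ if the $G_t$ are uniformly equivalent (\cite[Section 5]{GJS}, \cite[Theorem 1.1]{JS}). The usual inequality $\Box\log(\tr_{G_0}G+\tr_GG_0)\le C\tr\om_0$ then shows that
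\begin{equation}\label{crude}
e^{-C(1+w)}\om_0\le\om\le e^{C(1+w)}\om_0,
\end{equation}
and that \emph{the flow extends if $w$ is bounded}.

\smallskip
(b) (Buchdahl \cite{Bu}.) Let $\alpha$ be a real $dd^c$-closed $(1,1)$-form. Assume that $\int\alpha^2>0$, that $\int\alpha\wedge\om'>0$ for some pluriclosed metric $\om'$, and that $\int_Y\alpha>0$ for every irreducible curve with $Y^2<0$. Then $\alpha+dd^cu>0$ for some smooth $u$. By minimality, $\int_Y\chi\ge0$ for such curves.

\smallskip
(c) There is a closed real $1$-form, written $df$ on the universal covering, such that the exact form $\tau=dd^cf$ on $S$ has $\int\tau\wedge\om_0>0$. Every closed real $(1,1)$-form $\alpha$ with $\int\alpha^2=0$ is of the form $c\tau+dd^cu$. Indeed, if also $\int\alpha\wedge\om_0=0$, some $\alpha-dd^cu$ is primitive, hence anti-self-dual, hence zero. If all the forms $dd^cf$ had degree zero, every class in $H^1(S,\mathbb R)$ would thus be the real part of a holomorphic form, and $b_1$ would be even.

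\smallskip
We put $v=w_\tau$ and $F=f+v$. The function $F$ is caloric on the covering, and $\p F$ is defined on $S$.

\subsection{Pointwise part of the proof}
Let $\nabla$ and $\bar\nabla$ be the $(1,0)$ and $(0,1)$ parts of the Chern connection. For a $(1,0)$-form $\xi$ depending on $t$, set
$$(\mathcal D\xi)_j=\dot\xi_j-\p_j\dv\xi+g^{k\bar l}\p_{\bar l}(\p\xi)_{jk},\qquad X_{p\bar k}=\nabla_{\bar k}\xi_p,\qquad E_{p\bar k}=\xi_j\overline{H_{jk\bar p}}.$$
Here and below, repeated lower indices are summed in a unitary frame.

\begin{lem}\label{bochner}
We have $\Box|\xi|^2=2\re\langle\mathcal D\xi,\xi\rangle-|\nabla\xi|^2-|X+E|^2$. If $\xi$ is a local holomorphic form, independent of $t$ and without zeros, then $\log|\xi|$ is a subsolution.
\end{lem}
\begin{proof}
The trace of $\nabla_jX_{k\bar l}-\nabla_kX_{j\bar l}=\p_{\bar l}(\p\xi)_{jk}-H_{jk\bar p}X_{p\bar l}$ gives
$$\dot\xi_j-\nabla_k\nabla_{\bar k}\xi_j=(\mathcal D\xi)_j-H_{jk\bar p}X_{p\bar k}.$$
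In $\Box|\xi|^2$, the term in $\mathsf S$ coming from $[\nabla_k,\nabla_{\bar k}]$ cancels the one coming from \eqref{flow}. Hence
$$\Box|\xi|^2=2\re\langle\dot\xi-\nabla_k\nabla_{\bar k}\xi,\xi\rangle-|\nabla\xi|^2-|X|^2-|\eta|^2|\xi|^2.$$
Since $|E|^2=|\eta|^2|\xi|^2$, the formula follows. In the holomorphic case $\mathcal D\xi=0$ and $|\p|\xi|^2|\le|\xi||\nabla\xi|$, which gives the second assertion.
\end{proof}

\begin{prop}\label{mono}
For all $c\in\mathbb R$, we have $\dot\psi+c\dot v+|V+\frac c2\p F|^2\le C(1+c^2)$. Consequently
\begin{equation}\label{basic}
\dot\psi+|V|^2\le C,\qquad \psi\le C,\qquad |\p F|\le C,\qquad \int_0^t|V_s|_s^2\,ds\le C-\psi_t\le C\La.
\end{equation}
Moreover $|w_\alpha|\le C_\alpha\sqrt\La$ for every closed real $(1,1)$-form $\alpha$ with $\int\alpha^2=0$.
\end{prop}
\begin{proof}
The formula for $\dot H$ gives $(\mathcal D\eta)_j=-\dot g_{p\bar k}H_{jk\bar p}+\p_j|\eta|^2$. Also $\mathcal D\p u=\p\Box u$ for any function $u$. So $\xi=V+\frac c2\p F$ satisfies $(\mathcal D\xi)_j=-\dot g_{p\bar k}H_{jk\bar p}$, and $\langle\mathcal D\xi,\xi\rangle=-\langle\dot g,E\rangle$.

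Let $\Theta=\chi+c\tau+dd^c(\psi+cv)$ and $a=\tr\Theta=\dot\psi+c\dot v$. We have $\dot\Theta=dd^ca$, and $\Theta=\dot g+X+X^*$ by \eqref{flowV}. Hence $\Box a=-\langle\dot g,\Theta\rangle=-|\dot g|^2-2\re\langle\dot g,X\rangle$. By Lemma \ref{bochner},
$$\Box(a+|\xi|^2)=-|\nabla\xi|^2-|\dot g+X+E|^2\le0.$$
The maximum principle gives the first assertion. Taking $c=0$ and $c\to\infty$ gives \eqref{basic}. Integrating in time with $c=\pm\sqrt{\La(t)}$ gives $|v|\le C\sqrt\La$, and the last assertion follows from (c).
\end{proof}

In the next two lemmas, $(U_a)$ is a fixed finite open covering of $S$, and $\kappa\le1$ is the norm of a fixed holomorphic section of a Hermitian line bundle. The choice $\kappa=1$ is allowed. We shall often use that $\log(N+N')$ is a subsolution if $\log N$ and $\log N'$ are.

\begin{lem}\label{glue}
Let $u_a:U_a\times[0,t]\to[-\infty,\infty[$ be continuous functions which are smooth subsolutions where they are finite. Suppose that $u_a(\cdot,0)\le C_0$ and that $u_a\le u_b+\e\kappa^4$ on $U_a\cap U_b$ for all $a,b$, where $0<\e\le1$. Then $u_a\le C_0+2+C\e\,w_{\kappa^2\om_0}$.
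\end{lem}
\begin{proof}
Choose $\zeta_a\in C_c^\infty(U_a)$ with $0\le\zeta_a\le2$ and $\max_a\zeta_a\equiv2$. At $x\in S$ let $u$ be the maximum of the $u_a+\e\kappa^4\zeta_a$ over the indices with $x\in U_a$. By hypothesis, the indices with $x\notin\operatorname{supp}\zeta_a$ may be omitted, so $u$ is upper semicontinuous. We have $dd^c(\kappa^4\zeta_a)\ge-C\kappa^2\om_0$. Thus $u-C\e\,w_{\kappa^2\om_0}$ is touched from below by a smooth subsolution at each point where it is finite, and the maximum principle applies.
\end{proof}

A \emph{torsion potential} is a local $(2,0)$-form $B$ with $\p_{\bar l}B_{jk}=H_{jk\bar l}$. These exist on Stein open sets because $\bar\p\p\om=0$.

\begin{lem}\label{dilaton}
Suppose that $\om_0$ has bounded torsion potentials $B_a$ on $U_a$ with $|B_a-B_b|_0\le C\kappa^4$. (For $\kappa=1$ this holds on a suitable covering.) Then
$$\phi\le C\La+4\log(1+w_{\kappa^2\om_0}).$$
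\end{lem}
\begin{proof}
Let $B=B_a$ evolve by $\dot B=-\p\eta$. It remains a torsion potential, and $B_a-B_b$ does not depend on $t$. With $|B|^2=|B_{12}|^2/\det g$ we have $|\bar\nabla B|=|\eta|$. Since $H_{jk\bar p}\eta_p=0$, we also have
$\nabla_l\nabla_{\bar l}B_{jk}=\nabla_k\eta_j-\nabla_j\eta_k=\dot B_{jk}$. Therefore
$$\Box|B|^2=-|\nabla B|^2-|\eta|^2-2|\eta|^2|B|^2.$$
Put $y=1+|B|^2$. From $|\p y|\le|B|(|\nabla B|+|\eta|)$ we get
$$y^2\,\Box\log y\le-\bigl(|\nabla B|-|B|^2|\eta|\bigr)^2-|\eta|^2y^2.$$
So the logarithms of $N_a=e^{\phi/4}(1+|B_a|^2)^{1/2}$ and $N=e^{-\phi/4}$ are subsolutions. Fix $(x,t)$ and $\La=\La(t)$. On $[0,t]$,
$$|N_a-N_b|\le e^{\phi/4}e^{-(\phi+\psi)/2}|B_a-B_b|_0\le C_1e^{\La/2}\kappa^4N.$$
Apply Lemma \ref{glue} to $u_a=\log(N+\e C_1^{-1}e^{-\La/2}N_a)$ with $1/\e=1+w_{\kappa^2\om_0}(x,t)$. It gives $\e\,e^{-\La/2}e^{\phi(x,t)/4}\le C$.
\end{proof}

\subsection{Integral part of the proof}
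For $0\le s<T$, let $w^s$ solve $\Box w^s=\tr\om_s$ on $[s,T[$ with $w^s(\cdot,s)=0$. Thus $w^0=w$. We estimate $w^s$ by differentiating with respect to $s$.

\begin{prop}\label{average}
For $0\le t_0\le t<T$ and every Borel set $A$ with $|A|>0$, the mean value of $w^{t_0}(\cdot,t)$ on $A$ with respect to $dV_0$ is at most
$$C(t-t_0)\,\La\Bigl(\log\frac1{|A|}+\La+\Phi^2\Bigr).$$
\end{prop}
\begin{proof}
By approximation it is enough to bound $\int w^{t_0}(\cdot,t)\,d\mu_t$, where $\mu_t$ is a smooth positive probability measure with $\mu_t\le C|A|^{-1}dV_0$. Solving the adjoint heat equation backwards, we get positive probability measures $\mu_r=p_rdV_r$, $0\le r\le t$, such that $\frac d{dr}\int u\,d\mu_r=\int\Box u\,d\mu_r$ for all $u$. Let $J=\p\log p+\eta$. By \eqref{parts},
\begin{equation}\label{J}
\int\dv\xi\,d\mu_r=-\int\langle\xi,J\rangle\,d\mu_r.
\end{equation}

1) We first bound $I=\int_0^t\!\int|J|^2d\mu_rdr$. Let $k=\log(\mu_r/dV_0)-\psi=\log p+\phi$, so that $\p k=J+\eta-2V$. By \eqref{J}, $\int\langle\eta,J\rangle d\mu_r=\int|\eta|^2d\mu_r$, and
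\begin{align*}
\frac d{dr}\int k\,d\mu_r&=\int\bigl(-\dot\psi+\re\langle\p k,J\rangle\bigr)d\mu_r\\
&=\int\bigl(-\dot\psi-|V|^2+|J-V|^2+|\eta|^2\bigr)d\mu_r.
\end{align*}
Jensen's inequality gives $\int k\,d\mu_0\ge-C$. Hence, by \eqref{basic},
$$\int_0^t\!\!\int\bigl(|J-V|^2+|\eta|^2\bigr)d\mu_rdr\le\log\frac1{|A|}+C\La.$$
Next, $2|\p\phi|^2=2\phi\Box\phi-\Box\phi^2\le2\Phi\Box\phi-\Box\phi^2$, so $\int_0^t\!\int|\p\phi|^2d\mu_rdr\le\Phi^2$. As $J=(J-V)+\eta-\frac12\p\phi$, we obtain $I\le C(\log\frac1{|A|}+\La+\Phi^2)$.

2) Let $\mathcal W(s)=\int w^s(\cdot,t)\,d\mu_t=\int_s^t\!\int\tr_r\om_s\,d\mu_rdr$. For fixed $s$, \eqref{flowV} gives
$$\tr_r\dot\om_s=(\p_r-\Delta_r)(\psi_r-\psi_s)-2\re\dv_rV_s.$$
Therefore, by \eqref{J},
$$-\mathcal W'(s)=2+\int(\psi_s-\psi_t)\,d\mu_t-2\re\int_s^t\!\!\int\langle V_s,J_r\rangle_r\,d\mu_rdr.$$
Since $|V_s|_r^2\le|V_s|_s^2\tr_r\om_s$, the Cauchy--Schwarz inequality yields
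$$-\mathcal W'(s)\le C\La+2\sqrt{\mathcal W(s)}\,a(s),\qquad a(s)^2=\int_s^t\!\!\int|V_s|_s^2\,|J_r|_r^2\,d\mu_rdr.$$
Integrating first in $s$ at each point of $S$, we get $\int_{t_0}^ta^2ds\le C\La I$ from \eqref{basic}. As $\mathcal W(t)=0$, the maximum $\mathcal W_*$ of $\mathcal W$ on $[t_0,t]$ satisfies
$$\mathcal W_*\le C(t-t_0)\La+C\sqrt{\mathcal W_*\,(t-t_0)\La I}.$$
Thus $\mathcal W_*\le C(t-t_0)\La(1+I)$.
\end{proof}

The next lemma turns such mean value bounds into pointwise bounds.

\begin{lem}\label{thick}
Let $u:S\times[0,t]\to[-\infty,\infty[$ be continuous, and smooth where it is finite. Suppose that $u$ attains a finite maximum $u_*$ at $(x,t)$, and that $u(\cdot,0)\le u_*-1$. Let $\Gamma\ge1$ and let $\mathbb B$ be a ball with centre $x$ and radius $\ge e^{-\Gamma}$. Suppose that on $\Sigma=\{u>u_*-1\}\cap(\mathbb B\times[0,t])$ we have
$$\Box u\le e^\Gamma,\qquad e^{-\Gamma}\om_0\le\om\le e^\Gamma\om_0.$$
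Then some time slice $A$ of $\Sigma$ satisfies $|A|\ge e^{-C\Gamma}$, with $C$ independent of $u$ and $\Gamma$.
\end{lem}
\begin{proof}
In a chart of a fixed finite atlas, translated so that $x=0$, the ball $\mathbb B$ contains $\{|z|\le r\}$ with $r=e^{-\Gamma}/C$. The function $\tilde u=u-u_*+1-|z|^2/r^2$ is $\le0$ on the parabolic boundary of $\{|z|<r\}\times[0,t]$. It equals $1$ at $(x,t)$ and is positive only on $\Sigma$. Write $\Delta=a^{ij}\p_i\p_j$ in real coordinates. The parabolic Alexandrov inequality of Krylov and Tso \cite{Ts} states that
$$(\max\tilde u)^5\le Cr^4\int_{\{\tilde u>0\}}\frac{(\Box\tilde u)_+^5}{\det(a^{ij})}.$$
The integrand is at most $e^{C\Gamma}$, so $\Sigma$ has measure at least $e^{-C\Gamma}$. We conclude by Fubini's theorem, as $t\le T$.
\end{proof}

\begin{thm}\label{criterion}
If $\La$ is bounded on $[0,T[$, the flow extends beyond $T$.
\end{thm}
\begin{proof}
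Fix $t_0<T$. We have $\int\tau^2=0$ and $\int\tau\wedge\om_{t_0}=\int\tau\wedge\om_0>0$. Also $\int_Y\om_{t_0}\ge\int_Y\om_0$ for irreducible curves with $Y^2<0$. By (b), $2\om_{t_0}-\om_0+c\tau+dd^cu>0$ for some large $c$ and some $u$. Then $w-2w^{t_0}-cv+u$ is a subsolution. Since $v$ is bounded,
$$w\le2w^{t_0}+C_{t_0}\quad\text{on }[t_0,T[.$$
Suppose that $w$ is unbounded, and take $(x,t)$ with $M=w(x,t)=\max_{S\times[0,t]}w$ large. Lemma \ref{dilaton} with $\kappa=1$ gives $\Phi(t)\le C\log M$. By \eqref{crude}, Lemma \ref{thick} applies to $w$ with $\Gamma=CM$. So at some time $t'\le t$ we have $w>M-1$ on a set $A$ with $|A|\ge e^{-CM}$. For large $M$, necessarily $t'>t_0$, and Proposition \ref{average} gives
$$M-1\le C(T-t_0)M+C_{t_0}.$$
Here $C$ does not depend on $t_0$. Choosing $C(T-t_0)<1$ and letting $M\to\infty$ gives a contradiction. So $w$ is bounded and (a) applies.
\end{proof}

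\section{A positive current at the final time}

\begin{lem}\label{volume}
We have $C^{-1}\le\Vol_t(S)\le C$. For each $\e>0$ there is $a$ such that
$$\Vol_t\bigl(\{\phi>a\}\cup\{\psi<-2a\}\bigr)\le\e\qquad\text{for all }t<T.$$
\end{lem}
\begin{proof}
The integral $\int\dot\psi\,dV=\int\chi\wedge(\om_0+t\chi)$ is bounded. By \eqref{parts}, $\eta$ and $\p\phi$ are $L^2$-orthogonal. So \eqref{basic} gives
\begin{equation}\label{L1}
\int\bigl(|\dot\psi|+|\eta|^2+|\p\phi|^2\bigr)dV\le C\bigl(1+\Vol_t(S)\bigr).
\end{equation}
As $\frac d{dt}\Vol_t(S)=\int(\dot\psi+2|\eta|^2)dV$, the volume is bounded above. It is bounded below because
$$0<\int\tau\wedge\om_0=\int\Delta F\,dV=-\int\langle\p F,\eta\rangle dV\le C\Vol_t(S)^{1/2}.$$
Fix a smooth function $\mathbb R\to[0,1]$ equal to $0$ on $]-\infty,-1]$ and to $1$ on $[0,\infty[$. Let $\beta$ be its translate by $a$. By \eqref{parts} and \eqref{L1},
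$$\frac d{dt}\int\beta(\phi)dV=\int\bigl(\beta\dot\psi+2(\beta+\beta')|\eta|^2-(\beta'+\beta'')|\p\phi|^2\bigr)dV\le C,$$
with $C$ independent of $a$. If $a\ge\Phi(T-\delta)+1$, it follows that $\Vol_t\{\phi>a\}\le C\delta$ for all $t$. Finally $\Vol_t\{\phi\le a,\ \psi<-2a\}\le e^{-a}\Vol_0(S)$.
\end{proof}

For a positive $(1,1)$-current $R$, let $\mathcal U_R(x)=\int d(x,\cdot)^{-2}R\wedge\om_0$.

\begin{prop}\label{current}
There is a positive $dd^c$-closed $(1,1)$-current $R$ on $S$ such that, for every $t<T$, we have $-\psi_t\le C+C\,\mathcal U_R$ almost everywhere.
\end{prop}
\begin{proof}
1) By Lemma \ref{volume}, there is a constant $b>0$ such that all the forms $\alpha_t=b\om_t+\chi$ satisfy $\int\alpha_t^2\ge1$ and $\int\alpha_t\wedge\om_t>0$. By (b), each $\alpha_t$ is a Hermitian metric up to a $dd^c$-exact form. Cherrier's theorem \cite{Ch} solves $(\alpha+dd^cq)^2=e^q\Omega$ for any Hermitian metric $\alpha$ and any smooth volume form $\Omega$. So there is a smooth function $q=q_t$ with
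$$R_t:=\alpha_t+dd^cq>0,\qquad R_t^2=e^{q-\psi}\om^2.$$
At a maximum point of $q-\psi$ we have $\tr R_t\le2b+\tr(\chi+dd^c\psi)=2b+\dot\psi\le C$, hence $R_t^2\le C\om^2$. Therefore $q-\psi\le C$ on $S$.

On the other hand $\int e^{q-\psi}\om^2=\int\alpha_t^2\ge1$. So $q-\psi\ge-C$ on a set of $\om_t$-volume at least $1/C$. By Lemma \ref{volume}, we have $\phi\le C$ and $\psi\ge-C$ on half of this volume. There $q\ge-C$ and $dV\le CdV_0$. We conclude that
\begin{equation}\label{bulk}
|\{q\ge-C\}|\ge1/C.
\end{equation}

2) Let $m(t)=\int\om_t\wedge\om_0$, and let $\bar q$ be the $dV_0$-mean of $q$. The operator $\Delta_0$ has a Green function with $0\le\mathcal G(x,y)\le Cd(x,y)^{-2}$, and
$$q(x)=\bar q-\int\mathcal G(x,\cdot)\,(R_t-\alpha_t)\wedge\om_0.$$
Since $\int R_t\wedge\om_0=\int\alpha_t\wedge\om_0\le C(1+m)$, we get $\|q-\bar q\|_{L^1(dV_0)}\le C(1+m)$. By \eqref{bulk}, $\bar q\ge-C(1+m)$. As $\alpha_t\ge\chi$, it follows that
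\begin{equation}\label{green}
-\psi_t\le C-q\le C\bigl(1+m(t)\bigr)+C\,\mathcal U_{R_t}.
\end{equation}
In particular $\int(-\psi_t)dV_0\le C(1+m(t))$.

3) We show that $m$ is bounded. By \eqref{flowV}, by \eqref{parts} for $\om_0$, and since $|V|_0^2\le|V|^2\tr_0\om$,
$$\dot m\le C+C\int|V|_0\,dV_0\le C+C\sqrt m\,\Bigl(\int|V|^2dV_0\Bigr)^{1/2}.$$
By \eqref{basic} and step 2), $\int_0^t\!\int|V_s|_s^2dV_0\,ds\le C(1+m(t))$. So $m_*=\max_{[t_0,t]}m$ satisfies
$$m_*\le m(t_0)+C+C\sqrt{T-t_0}\,(1+m_*).$$
Taking $t_0$ close to $T$ proves the claim.

4) Choose $t_j\to T$ such that $R_{t_j}$ converges weakly to a current $R$. Then $\mathcal U_{R_{t_j}}\to\mathcal U_R$ in $L^1$. For $t_j\ge t$ we have $-\psi_t\le C-\psi_{t_j}$, because $\dot\psi\le C$. We conclude by \eqref{green}.
\end{proof}

\section{Twisted $1$-forms and ellipticity on Kato surfaces}

In this section $S$ is a Kato surface, $\hat S$ is its universal covering, and $\gamma$ generates the deck group $\mathbb Z$. Let $D$ be the reduced divisor formed by all the curves of $S$, and $\hat D$ its preimage. Let $\varrho\le1$ be the norm of the canonical section of $\mathcal O(D)$ for a smooth metric. We recall the following from \cite{D84,DO,En}.
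\begin{itemize}
\item If $S$ is intermediate or Inoue--Hirzebruch, $D$ consists of $b_2(S)$ rational curves with negative definite intersection matrix. Each connected component of $D$ contains a cycle. The twisted logarithmic form $\theta$ is given, in the normal form of the contracting germ, by $dz_2/z_2$ or by $a\,dz_1/z_1+b\,dz_2/z_2$ respectively. We put $D_0=0$ and $D_1=D$.
\item If $S$ is an Enoki surface, the rational curves form a cycle $D_0$ homologous to zero. Its preimage is connected, and is the divisor of a holomorphic function $z$ with $\gamma^*z=\lambda z$, $|\lambda|\ne1$. The form $\theta=dz$ has no zero outside this divisor. We have $D=D_0+D_1$. Here either $D_1=0$, or $D_1$ is an elliptic curve disjoint from $D_0$ with $D_1^2<0$, and then $K_S=\mathcal O(-D)$.
\end{itemize}
In all cases $\theta$ is a meromorphic $1$-form on $\hat S$ without zeros or poles outside $\hat D$, and $\gamma^*\theta=\lambda\theta$ for some $\lambda\in\mathbb C^*$.

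\begin{lem}\label{kato}
\begin{enumerate}
\item There is an effective divisor $D'$ with support $D$ whose class in $H^2(S,\mathbb R)$ is a multiple of $c_1(K_S)$.
\item There is a real $(1,1)$-form $\chi'\ge-C\varrho^2\om_0$ such that $\chi'-\chi$ is exact.
\item The hypothesis of Lemma \ref{dilaton} holds with $\kappa=\varrho$.
\end{enumerate}
\end{lem}
\begin{proof}
The components $Y$ of $D_1$ satisfy $K_S\cdot Y\ge0$. Those with $K_S\cdot Y=0$ are smooth rational $(-2)$-curves. By negative definiteness they form ADE configurations, which contain no cycle.

(1) For an Enoki surface take $D'=D$. Otherwise the curves span $H^2(S,\mathbb Q)$, so $-K_S$ is numerically equivalent to a $\mathbb Q$-divisor supported in $D$. This divisor has degree $\le0$ on each curve, and degree $<0$ on some curve of each connected component. By negative definiteness all its coefficients are positive, and we clear denominators.

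For (2) and (3), note first that if $D_0\ne0$, then $K_S(D_0)$ is trivial on $D_0$ by adjunction, and
\begin{equation}\label{van}
H^1\bigl(D_0,\mathcal O_{D_0}(-jD_0)\bigr)=0\qquad(j\ge1).
\end{equation}
Indeed, the Euler characteristic is zero. A section is a constant function on the preimage of $D_0$ with multiplier $\lambda^{-j}\neq1$, so it vanishes.

(2) We take for $\chi'$ the curvature of a metric on $K_S(D_0)$, which we only need to specify near $D$. Near $D_1$, contract the ADE configurations. Then $K_S$ is the pull-back of a line bundle which is ample on the image of $D_1$. That bundle has a positively curved metric near this image, and we pull it back. Near $D_0$, by \eqref{van}, the trivialization of $K_S(D_0)$ extends to the subspace $4D_0$. Lift it to local holomorphic frames, whose ratios are $1$ modulo $\mathcal O(-4D_0)$. Gluing the corresponding flat metrics by a partition of unity gives curvature $O(\varrho^2)$.

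(3) We have $H^1(4D_0,K_S|_{4D_0})=0$ by \eqref{van}. On a strictly pseudoconvex neighbourhood of $D_1$, $H^1(K_S)$ vanishes by the Grauert--Riemenschneider theorem, and $H^2$ vanishes for coherent sheaves. Hence $H^1(4D,K_S|_{4D})=0$. Take torsion potentials $B_a$ on a finite Stein covering. The holomorphic cocycle $B_a-B_b$ is then a coboundary modulo $K_S(-4D)$. It remains to correct the $B_a$ by holomorphic forms and to shrink the covering.
\end{proof}

The next lemma improves the exponential dependence on $w$ in \eqref{crude} to a polynomial one.

\begin{lem}\label{ellip}
On $S\setminus D$ we have $\tr\om_0\le(1+w)^2e^{C\La}\varrho^{-C}$.
\end{lem}
\begin{proof}
Fix $(x,t)$ and $\La=\La(t)$, and work on $[0,t]$. Let $s'$ be the canonical section of $\mathcal O(D')$, and $\Theta$ the curvature of a smooth metric on this bundle. The form $\Theta$ is a multiple of $\chi$ plus an exact form, so $|w_\Theta|\le C\La$ by Proposition \ref{mono}. For a suitable $C$, the function $P=-\log|s'|^2+w_\Theta+C\La$ is caloric outside $D$ and satisfies
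$$\La-\log\varrho\le P\le C(\La-\log\varrho).$$

Cover $S$ by small balls $U_a$, and lift them to $\hat S$. Let $\sigma_a$ be a holomorphic $2$-form without zeros near $\overline U_a$. By the Nullstellensatz there is a meromorphic $1$-form $\xi_a$ near $\overline U_a$, with poles only in $D$, such that $\xi_a\wedge\theta=\sigma_a$. Choose $c\in\mathbb R$ so that $e^{-cF}|\theta|$ is $\gamma$-invariant, and put
$$N=e^{-cF}|\theta|,\qquad N_a=e^{cF+\psi/2}\,|\xi_a|/|\sigma_a|_0.$$
A change of lift multiplies $\theta$ and $\xi_a$ by inverse constants and does not change these functions. Since $F$ and $\psi-\log|\sigma_a|_0^2$ are caloric, $\log N$ and $\log N_a$ are subsolutions outside $D$, by Lemma \ref{bochner}.

On $U_a\cap U_b$, computed in the same lift, $\xi_a-(\sigma_a/\sigma_b)\xi_b$ is $\theta$ times a meromorphic function with poles only in $D$. As $|v|\le C\sqrt\La$ and $\psi\le C$,
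$$|N_a-N_b|\le e^{C\La}\varrho^{-C}N\le e^{kP}N$$
for a large constant $k$ independent of $t$. For $0<\e\le1$ let
$$u_a=\log(N+\e\,e^{-kP}N_a)-kP.$$
These are subsolutions with $|u_a-u_b|\le\e$. If $k$ is large enough, they tend to $-\infty$ along $D$ and satisfy $u_a(\cdot,0)\le C$. Lemma \ref{glue} with $\kappa=1$ and $1/\e=1+w(x,t)$ gives $u_a(x,t)\le C$. Hence
$$|\theta|+|\xi_a|\le(1+w)e^{C\La}\varrho^{-C}\quad\text{at }(x,t).$$
This proves the lemma, because the differentials of local coordinates are combinations of $\theta$ and $\xi_a$ with coefficients $O(\varrho^{-C})$.
\end{proof}

Fix a smooth function $\zeta:\mathbb R\to[0,1]$ equal to $0$ on $]-\infty,1]$ and to $1$ on $[2,\infty[$. For $0<\delta\le1$ put $\vartheta_\delta=\varrho^2(1-\zeta(\varrho/\delta))\,\om_0$, so that $\vartheta_1=\varrho^2\om_0$. Let
$$M=M(t)=\max\Bigl\{\La(t),\ \max_{S\times[0,t]}(w-1/\varrho)\Bigr\}.$$

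\begin{lem}\label{dyadic}
On $S\times[0,t]$ we have $0\le w_{\vartheta_\delta}\le C(\delta^2M+\delta)$.
\end{lem}
\begin{proof}
Let $\delta_j=2^{-j}\delta$ and $\zeta_j=\zeta(\varrho/\delta_j)$. The function $w_{\zeta_j\om_0}$ is at most $w$, and it is caloric on $\{\varrho<\delta_j\}$. By the maximum principle it is at most $M+1/\delta_j$. For every $n$ we have $\vartheta_\delta\le(16\sum_{j=1}^n\delta_j^2\zeta_j+4\delta_n^2)\,\om_0$. Letting $n\to\infty$ gives $w_{\vartheta_\delta}\le16\sum_j\delta_j^2(M+1/\delta_j)$.
\end{proof}

\begin{prop}\label{poly}
We have $M\le C\La^3$, and on $(S\setminus D)\times[0,t]$,
$$e^{-C\La}\varrho^{C}\om_0\le\om\le e^{C\La}\varrho^{-C}\om_0.$$
\end{prop}
\begin{proof}
Lemmas \ref{dilaton}, \ref{kato}(3) and \ref{dyadic} give $\Phi\le C(\La+\log M)$. In dimension two,
\begin{equation}\label{upper}
\tr_0\om=e^{\psi+\phi}\tr\om_0\le Ce^{\Phi}\tr\om_0.
\end{equation}
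So the second assertion follows from the first and Lemma \ref{ellip}.

For the first we may assume that $M>\La$. Then $u=w-1/\varrho$ attains its maximum $M$ at some point $(x,t')$. Put $W=M+1/\varrho(x)$. On a ball $\mathbb B$ with centre $x$ and radius $\varrho(x)/C\ge1/(CW)$ we have $\varrho(x)/2\le\varrho\le2\varrho(x)$. On $\mathbb B\times[0,t']$, therefore,
$$1/\varrho\le2W,\qquad w\le2W,\qquad \Box u\le CW^3\tr\om_0.$$
By Lemma \ref{ellip} and \eqref{upper}, Lemma \ref{thick} applies with $\Gamma=C(\La+\log W)$. On the resulting slice $A$ we have $w>M-1+1/(2\varrho(x))\ge W/2$. Proposition \ref{average} with $t_0=0$ gives $W\le C\La(\La+\log W)^2$. Hence $M\le W\le C\La^3$.
\end{proof}

\begin{cor}\label{far}
If $\La(t)$ is large, there is a point of $S\times[0,t]$ where $\varrho\ge\La^{-2}$ and $-\psi\ge\La-C\sqrt\La$.
\end{cor}
\begin{proof}
Take $\delta=\La^{-2}$, so that $w_{\vartheta_\delta}\le C$. By Lemma \ref{kato}(2), $u=-w_{\chi'}-Cw_{\vartheta_\delta}$ is a subsolution on $\{\varrho<\delta\}$ for a suitable $C$. By Proposition \ref{mono}, $|u+\psi|\le C\sqrt\La$. As $u(\cdot,0)=0$, the maximum of $u$ is attained on $\{\varrho\ge\delta\}$.
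\end{proof}

\section{Global existence on surfaces in class VII$_0^+$}

We need the following properties of a positive $dd^c$-closed $(1,1)$-current $R$ on a compact complex surface. Here $\mathcal H^2$ is the two-dimensional Hausdorff measure.
\begin{itemize}
\item[(i)] If $Y$ is a compact irreducible curve, then $\mathbf 1_YR=c[Y]$ for a constant $c\ge0$ \cite{Ba}.
\item[(ii)] In a chart, the Euclidean mass of $R$ on a ball of fixed centre and radius $r$, divided by $r^2$, is nondecreasing in $r$ (Skoda). Its limit at $0$ defines the Lelong number $\nu(R,\cdot)$. For $\e>0$ the set $\{\nu\ge\e\}$ is closed, and on this set $\e\,\mathcal H^2\le C\,R\wedge\om_0$ (see \cite[Section 4]{DL}).
\item[(iii)] If $R\ne0$ and $\operatorname{supp}R$ has finite $\mathcal H^2$-measure, then $\operatorname{supp}R$ is a complex curve (\cite{DL}, Theorem 4 of the arXiv version).
\end{itemize}

\begin{thm}\label{main}
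Let $S$ be a Kato surface, or a minimal non-K\"ahler compact complex surface with $c_1^2(S)=0$. For every pluriclosed metric $\om_0$ on $S$, the pluriclosed flow starting at $\om_0$ has a smooth solution on $[0,\infty[$.
\end{thm}
\begin{proof}
Short-time existence and uniqueness are proved in \cite{ST10}. Suppose that the maximal time $T$ is finite. By Theorem \ref{criterion}, $\La(t)\to\infty$ as $t\to T$. If $c_1^2(S)=0$, Proposition \ref{mono} with $\alpha=\chi$ gives $\La\le C\sqrt\La$, a contradiction. Let now $S$ be a Kato surface.

\smallskip
1) Let $R$ be the current of Proposition \ref{current}. By (i), $R$ is the sum of an effective real divisor supported in $D$ and of a positive $dd^c$-closed current $R'$ which has no mass on any curve. The potential of the divisor is at most $C-C\log\varrho$. So there is $c_0\ge1$ such that, for all $t<T$,
\begin{equation}\label{dom}
-\psi_t+c_0\log\varrho\le C+C\,\mathcal U_{R'}\quad\text{almost everywhere.}
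\end{equation}

Fix $\e>0$. By (ii), $Z=\{\nu(R',\cdot)\ge\e\}$ is compact, has finite $\mathcal H^2$-measure and contains no curve. By (iii), it supports no nonzero positive $dd^c$-closed current. Hence some smooth function $h$ on $S$ has $dd^ch>0$ at every point of $Z$. Indeed, otherwise the Hahn--Banach theorem would separate the subspace $dd^cC^\infty(S)$ from the open cone of positive forms in $C^0(Z,\Lambda^{1,1}_{\mathbb R}T^*S)$, and would produce such a current.

The form $dd^c\log\varrho$ on $S\setminus D$ is the restriction of a smooth form on $S$. After multiplying $h$ by a large constant, the function
$$u=-\psi+c_0\log\varrho+h$$
therefore satisfies
$$\Box u=-\tr(\chi+c_0\,dd^c\log\varrho+dd^ch)<0\quad\text{on }U\setminus D,$$
where $U$ is an open neighbourhood of $Z$ independent of $t$. On all of $S\setminus D$ we have $\Box u\le C_\e\tr\om_0$. Choose $r_0>0$ so that the closed $r_0$-neighbourhood $L$ of $S\setminus U$ does not meet $Z$.

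\smallskip
2) We claim that for every Borel set $A\subset L$ with $|A|>0$,
\begin{equation}\label{mean}
\text{the mean value of $\mathcal U_{R'}$ on $A$ is at most }\ C\e\log\frac1{|A|}+C_\e.
\end{equation}
Let $n(y,r)$ be the mass of $R'\wedge\om_0$ on the ball with centre $y$ and radius $r$. Then $\mathcal U_{R'}(y)=2\int_0^\infty n(y,r)r^{-3}dr$. By (ii), applied in a fixed finite atlas, and by compactness, there is $r_\e\in\,]0,1[$ such that $n(y,r)\le C\e r^2$ for $y\in L$ and $r\le r_\e$. So the radii $r\ge|A|^{1/2}$ contribute at most $C\e\log\frac1{|A|}+C_\e$ at each point of $L$. Since $\int_Sn(y,r)\,dV_0(y)\le Cr^4$, the smaller radii contribute at most $C|A|$ to the integral over $S$. This proves \eqref{mean}.

\smallskip
3) Take $t$ so that $\La=\La(t)$ is large in terms of $\e$. By Corollary \ref{far}, the maximum $u_*$ of $u$ on $S\times[0,t]$ satisfies
$$u_*\ge\La-C\sqrt\La-2c_0\log\La-C_\e\ge\La/2+1.$$
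As $u(\cdot,0)\le C_\e$, it is attained at a point $(x,t')$ with $t'>0$ and $x\notin D$. There $\Box u\ge0$, so $x\notin U$.

On $\{u>u_*-1\}$ we have $-\log\varrho\le\La+C_\e\le2\La$. By Proposition \ref{poly}, Lemma \ref{thick} applies on the ball with centre $x$ and radius $r_0$, with $\Gamma=C\La$. This $C$ does not depend on $\e$, because the constants $C_\e$ and $1/r_0$ are at most $e^\La$. We obtain a set $A\subset L$ with $|A|\ge e^{-C\La}$ on which $u\ge\La/2$ at some time. Averaging \eqref{dom} over $A$ and using \eqref{mean}, we get
$$\La/2\le C\e\La+C_\e.$$
Choose $\e$ with $C\e<1/2$ and let $t\to T$. This is a contradiction, so $T=\infty$.
\end{proof}

The corollary below relies on two results available as preprints: every surface in class VII$_0^+$ is a Kato surface (\cite{OA}, \cite[Theorem 1.2]{Li}), and Conjecture \ref{ST} holds on compact K\"ahler manifolds \cite{S26}.

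\begin{cor}\label{all}
On every minimal non-K\"ahler compact complex surface, the pluriclosed flow exists for all time, for every pluriclosed initial metric. Conjecture \ref{ST} holds for all minimal compact complex surfaces.
\end{cor}
\begin{proof}
By Kodaira's classification \cite{BHPV}, a minimal non-K\"ahler surface has $c_1^2=0$ or belongs to class VII$_0^+$. So Theorem \ref{main} applies. The remaining minimal surfaces are K\"ahler.
\end{proof}

\begin{rem}
We do not treat blown-up non-K\"ahler surfaces, for which Lemma \ref{kato} fails. Our constants depend on $T$, so the behaviour of the flow as $t\to\infty$, discussed in \cite{S20}, is not determined here.
\end{rem}

\end{document}
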